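\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath, amssymb, hyperref, times}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\pb}{\bar{\mathsf{p}}}
\newcommand{\qb}{\bar{\mathsf{q}}}
\newcommand{\tf}{\tau^{\flat}_{\xi}}

\begin{document}

\title[A slice genus bound for Thurston-Bennequin invariants]{A slice genus bound for Thurston-Bennequin invariants in all tight contact 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the slice-Bennequin inequality holds in $Y\times[0,1]$ for every tight contact 3-manifold $Y$, as conjectured by Hedden and Raoux. Consequently, the bound of Li and Wu for rational Thurston-Bennequin invariants has a refinement which needs no assumption on the Ozsv\'ath-Szab\'o contact invariant. The proof uses convex surfaces and Brouwer's fixed point theorem. For the 3-sphere, it gives a contact-geometric proof of the Milnor conjecture.
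\end{abstract}

\maketitle

\section{Introduction}

Suppose a Legendrian link $L$ bounds an embedded surface $\Sigma$ in a tight contact 3-manifold $(Y,\xi)$. The Bennequin-Eliashberg inequality \cite{b} \cite{e} states that
\begin{equation}\label{eq:main}
tb(L)+|rot(L;\Sigma)|\leq-\chi(\Sigma).
\end{equation}
For $(S^3,\xi_{std})$, Rudolph \cite{ru} extended it to surfaces in the 4-ball, using the gauge theory of Kronheimer and Mrowka \cite{km}. Plamenevskaya \cite{p} obtained a sharper bound from the $\tau$ invariant, and Hedden \cite{h} generalized her bound to closed contact manifolds whose Ozsv\'ath-Szab\'o invariant $c(\xi)$ is nonzero.

Now let $K$ be a knot of finite order $q$ in $H_1(Y;\mathbb Z)$, with rational Seifert surface $F$. Baker and Etnyre \cite{be} proved that its Legendrian representatives in a tight structure satisfy $tb_\Q(L)+rot_\Q(L;F)\leq-\chi(F)/q$. For closed $Y$ with $c(\xi)\neq0$, Li and Wu \cite[Theorem 1.1]{lw} proved
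\begin{equation}\label{eq:lw}
tb_\Q(L)+rot_\Q(L;F)\leq2\tau^\ast_{c(\xi)}(Y,K,F)-1.
\end{equation}
Hedden and Raoux \cite{hr1} \cite{hr2} showed that these $\tau$ invariants bound the genus of surfaces in $Y\times[0,1]$. They deduced (\ref{eq:main}) for such surfaces, and a rational version of it, when $c(\xi)\neq0$. Many tight contact structures have $c(\xi)=0$ \cite{ghv}, and for these the right side of (\ref{eq:lw}) is undefined. Hedden and Raoux conjectured that tightness alone implies the 4-dimensional bound \cite[Conjecture 1]{hr2}.

Our main theorem proves their conjecture. Throughout, contact structures are positive and cooriented. Spanning surfaces are smooth, compact and oriented, and have no closed components.

\begin{theorem}\label{thm:main}
A contact 3-manifold $(Y,\xi)$ is tight if and only if
$$tb(L)+|rot(L;\Sigma)|\leq-\chi(\Sigma)$$
for every properly embedded surface $\Sigma\subset Y\times[0,1]$ whose boundary is a Legendrian link $L\subset Y\times\{1\}$.
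\end{theorem}

The manifold $Y$ need not be compact. The theorem lets us remove the hypothesis $c(\xi)\neq0$ from (\ref{eq:lw}). In Section 6 we define a concordance invariant $\tf(Y,K,F)\in\R\cup\{\infty\}$. It is the smallest function which satisfies a bound of the form (\ref{eq:lw}) and changes by at most $g$ under a cobordism of genus $g$. The definition is formal, and the issue is finiteness. Let $\tilde F$ be the part of $F$ outside a tubular neighborhood of $K$. In the spirit of \cite{wy}, a \emph{Seifert framed slice surface} for $(K,F)$ is a surface in $Y\times[0,1]$ with boundary $\partial\tilde F\times\{1\}$ which is homologous to $\tilde F$ relative to its boundary.

\begin{theorem}\label{thm:tau}
The invariant $\tf(Y,K,F)$ is finite if and only if $\xi$ is tight. In that case every Legendrian representative $L$ of $K$ and every Seifert framed slice surface $\Sigma$ satisfy
$$tb_\Q(L)+rot_\Q(L;F)\leq2\tf(Y,K,F)-1\leq-\frac1q\chi(\Sigma).$$
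If $Y$ is closed and $c(\xi)\neq0$, then $\tf(Y,K,F)\leq\tau^\ast_{c(\xi)}(Y,K,F)$, and this inequality can be strict.
\end{theorem}

We also obtain the ``general Milnor conjecture'' \cite[Conjecture 2]{hr2}.

\begin{corollary}\label{cor:milnor}
A page of an open book supporting a tight contact structure on $Y$ maximizes Euler characteristic among the surfaces in $Y\times[0,1]$ with the same boundary and relative homology class.
\end{corollary}

The proof of Theorem \ref{thm:main} uses no gauge theory, Floer homology or Khovanov homology. As suggested in \cite{hr2}, we study the projection of $\Sigma$ to $Y$. If an embedded surface violates (\ref{eq:main}), one can push bypasses along it until an overtwisted disk appears. At a ribbon singularity, pushing one bypass may destroy another. However, a bypass can be duplicated, and for many parallel copies of the surface the duplicates make up for almost all of the losses. A fixed point argument then provides a consistent sequence of pushes.

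Moving bypasses between tight pieces is the method of Colin \cite{co} and Honda \cite{ho2}. Our polygon gates are versions of the pinwheels of Honda, Kazez and Mati\'c \cite{hkm2}. The parity rule (B2) below is the combinatorial form of their bypass relation \cite{hkm3}, which Iida and Suzuki \cite{is} recently applied to the equality case of Bennequin's inequality. The fixed point argument is an instance of Leray-Schauder continuation \cite{ls}.

Here is an outline of the paper. In Section 2, we prove an inequality for networks of tight balls which exchange bypasses. In Section 3, we construct the two kinds of balls that we need. In Section 4, we put ribbon surfaces in a standard position. In Section 5, we prove Theorem \ref{thm:main} and Corollary \ref{cor:milnor}. Section 6 treats rationally null-homologous knots, and Section 7 compares the bounds in examples.

\section{Networks of bypasses}

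We use the theory of convex surfaces \cite{gi} \cite{ho1}, and round edges without further comment. An \emph{arc of attachment} on a convex surface is a Legendrian arc $a$ which meets the dividing set transversely, in its endpoints and in one interior point. Up to Giroux flexibility, a \emph{bypass} along $a$ is a convex half-disk with Legendrian boundary which meets the surface transversely along $a$, and whose dividing set is one arc with both ends on $a$. We recall three facts.

\begin{itemize}
\item[(B1)] Pushing the surface across a bypass changes the three dividing arcs in a disk around $a$ to one of their two other rotations. Which one depends only on the side of the bypass. The layer swept out is also a bypass layer when viewed from its other boundary. Such a layer can be attached abstractly along any arc of attachment in a convex boundary \cite{ho1} \cite{ho2}.
\item[(B2)] On a sphere, an even number of the three dividing sets in (B1) are connected. This is checked on the five crossingless matchings of six points outside the disk.
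\item[(B3)] A tight ball with convex boundary has connected dividing set, and is determined by its boundary \cite{e2}. If a bypass is attached to it and the dividing set stays connected, then the bypass is trivial and the new ball is tight \cite{ho2} \cite{hkm2}.
\end{itemize}

Let $B$ be a tight ball with convex boundary. Let $P$ be a finite set of disjoint arcs of attachment on $\partial B$, called \emph{ports}. We order the pairs $(A,D)$ of subsets of $P$ by
$$(A,D)\leq(A',D')\quad\text{if}\quad A\subset A'\text{ and }D\supset D'.$$
If $A\cap D=\emptyset$, let $\Gamma(A,D)$ be the dividing set obtained by bypass moves from the outside along $A$ and from the inside along $D$. The pair is \emph{connected} if $A\cap D=\emptyset$ and $\Gamma(A,D)$ is connected. One should think that $B$ has received bypasses at $A$ and given up bypasses at $D$.

\begin{definition}
A \emph{gate of weight $w$} is such a ball with the following data: an upward closed set of \emph{allowed} pairs, a subset of \emph{good} pairs containing $(\emptyset,\emptyset)$, and a continuous map $\phi:[0,1]^P\to[0,1]^P$. We require:
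\begin{itemize}
\item[(G1)] Good pairs are connected. An allowed pair below a good pair is good.
\item[(G2)] A connected pair immediately above a good pair is good.
\item[(G3)] For each $s\in[0,1]^P$, the pair $(\{a:s_a\geq\frac12\},\{a:\phi_a(s)>0\})$ is allowed. If it is good, then
$$\#\{a:\phi_a(s)=1\}\geq\#\{a:s_a=1\}+w.$$
\end{itemize}
\end{definition}

Consider finitely many disjoint gates in $(Y,\xi)$, with exterior $E$. A \emph{wire} is an embedded convex rectangle in $E$ with Legendrian boundary. It must meet $\partial E$ transversely in exactly two opposite sides, which are ports, and its dividing set must consist of two arcs joining these sides. A \emph{network} is such a collection of gates together with disjoint wires. A port is \emph{free} if it lies on no wire.

\begin{proposition}\label{prop:network}
In a tight contact manifold, the total weight of the gates of a network is at most the number of its free ports.
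\end{proposition}

\begin{proof}
Let $\mathcal P$ be the set of all ports. If $a$ lies on a wire, let $\bar a$ be the other port of that wire. For $S\subset\mathcal P$, put $\bar S=\{\bar a:a\in S\text{ is not free}\}$. A pair of subsets of $\mathcal P$ is allowed, good or connected if it is so at every gate.

Suppose $S\cap\bar S=\emptyset$. For each $a\in S$, attach a bypass layer to $E$ along $a$. If $a$ is not free, the attached half-disk and the wire together form a bypass along $\bar a$, and we remove the layer of this bypass. For different $a$ these operations take place near disjoint wires or ports, so they commute. Call the result $E_S$. Its boundary has dividing set $\Gamma(\bar S,S)$. We say that $S$ is a \emph{tight state} if $(\bar S,S)$ is good and filling $E_S$ with tight balls gives a tight manifold. By hypothesis, $\emptyset$ is a tight state.

We first prove the following claim. \emph{If $S'=S\sqcup\{a\}$ and $(\bar S,S')$ is allowed, then $S$ is a tight state if and only if $S'$ is.}

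Suppose that one of them is. The pair $(\bar S,S')$ lies below both $(\bar S,S)$ and $(\bar S',S')$, so it is good and connected by (G1). In particular $\bar S\cap S'=\emptyset$, which implies $\bar S'\cap S'=\emptyset$. Attach the layer along $a$ to $E_S$ and fill with tight balls, obtaining a manifold $Z$. For $R=S$ and for $R=S'$, we have $Z=E_R\cup\mathcal B_R$, where $\mathcal B_R$ consists of these tight balls with at most one bypass attached. If $R$ is a tight state, then $\mathcal B_R$ is tight by (B3), so $Z$ is tight. Conversely, if $Z$ is tight, then so is $\mathcal B_R$. Hence $(\bar R,R)$ is connected, and it is good by (G2), so $R$ is a tight state. This proves the claim.

Next we define $\Phi:[0,1]^{\mathcal P}\to[0,1]^{\mathcal P}$. Given $z$, put $s_a=z_{\bar a}$, or $s_a=0$ if $a$ is free, and apply the map $\phi$ of each gate to $s$. Let
$$X=\{z:z=t\Phi(z)\text{ for some }t\in[0,1]\}.$$
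For $z\in X$, put $S_-(z)=\{a:z_a\geq\frac12\}$ and $S_+(z)=\{a:z_a>0\}$. By (G3) and upward closure, $(\bar S,S')$ is allowed whenever $S_-(z)\subset S\subset S'\subset S_+(z)$. By the claim, either all sets between $S_-(z)$ and $S_+(z)$ are tight states, or none is. Let $X_0\subset X$ be the set where they all are. It contains $0$.

If $z,z'\in X$ are at distance less than $\frac14$ in the maximum norm, then $\{a:z_a>\frac14\}$ lies between $S_-$ and $S_+$ for both points. So the continuous function
$$\kappa(z)=\max\{0,1-4\,\mathrm{dist}(z,X_0)\}$$
is $1$ on $X_0$ and $0$ on $X\setminus X_0$. By Brouwer's theorem there is a point with $z=\kappa(z)\Phi(z)$, and it lies in $X$. If it were not in $X_0$, it would equal $0\in X_0$. Hence $z\in X_0$ and $z=\Phi(z)$.

At this point $(\bar S_-,S_+)$ is good by (G1). Summing (G3) over the gates, the total weight is at most $\#\{a:z_a=1\}-\#\{a:s_a=1\}$. This is the number of free ports with $z_a=1$.
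\end{proof}

\section{Polygon gates and exchange gates}

Write $t_+=\max\{t,0\}$, and define
$$\rho(t)=\min\{1,(4t-2)_+\},\qquad\sigma(t)=(4t-3)_+.$$
Thus $\rho$ rises from $0$ to $1$ on $[\frac12,\frac34]$, and $\sigma$ does so on $[\frac34,1]$.

Let $\Delta$ be a convex disk with Legendrian boundary in a tight manifold, and let $\Delta\times I$ be an invariant neighborhood. The annulus $\partial\Delta\times I$ has one vertical dividing line over each arc of $\partial\Delta\setminus\Gamma_\Delta$. Let $R$ be a component of the positive region $R_+(\Delta)$, and assume $R\neq R_+(\Delta)$. Let $m_1,\dots,m_l$ be the lines over the arcs of $R\cap\partial\Delta$.

\begin{lemma}\label{lem:polygon}
For a suitable choice of heights, the horizontal arcs of attachment centered on $m_1,\dots,m_l$ make $\Delta\times I$ a gate of weight $2-l$.
\end{lemma}

We call it the \emph{polygon gate} of $R$.

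\begin{proof}
Orient $\partial\Delta$ so that edge rounding joins each endpoint of the dividing set of the top face to the preceding vertical line. Number the $m_i$ in this cyclic order, and let $m_i^-$ and $m_i^+$ be the lines just before and after $m_i$. The dividing arcs bounding $R$ join the top of $m_i$ to the top of $m_{i+1}^-$. Whenever $m_i^+=m_{i+1}^-$, place the port of $m_{i+1}$ higher than that of $m_i$. These conditions form no cycle, because $R\neq R_+(\Delta)$.

One of the two moves at the port of $m_i$ joins the upper parts of $m_i^-$ and $m_i$. It is the move from the outside. Indeed, this is a local question, so we can test it when $l=1$. In that case this move disconnects the dividing set, while $R$ gives a bypass inside the tight ball. It follows that the outside moves at all the ports create a separate closed curve through the upper parts of $m_1,m_2^-,m_2,\dots,m_1^-$. So $(P,\emptyset)$ is not connected.

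Call $(A,D)$ allowed if $P\setminus\{a\}\subset A$ for every $a\in D$. Call it good if, in addition, attaching bypasses along $A$ leaves the ball tight. A good pair has $A\neq P$, so either $D=\emptyset$ or $D=\{a\}=P\setminus A$. In the second case it is connected by (B2). This gives (G1), and (G2) follows from (B3).

Put $\phi_a(s)=\min_{a'\neq a}\rho(s_{a'})$, where an empty minimum is $1$. The pair in (G3) is allowed. If it is good, then at most $l-1$ of the $s_a$ equal $1$. If exactly $l-1$ do, then $\phi_a(s)=1$ at the remaining port. This gives (G3).
\end{proof}

For the second kind of gate, we work in the tight contact manifold
$$(\R^3,\ \ker(\cos\theta\,dy-\sin\theta\,dx)).$$
Both $\partial_x$ and $\partial_y$ are contact vector fields. The planes $x=\text{const}$ are convex, with dividing set $\{\sin\theta=0\}$. A \emph{lane of level $i$} is an arc of attachment
$$\{(x,y)\}\times[(2i-1)\pi,(2i+1)\pi].$$
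Lanes in one plane with distinct $y$-coordinates spell a word, whose letters are their levels.

Consider a box
$$[x_0,x_1]\times[y_0,y_1]\times[(2i-\tfrac32)\pi,(2i+\tfrac72)\pi].$$
It is an invariant neighborhood of a disk with five parallel dividing arcs. We write dividing sets on its left face $x=x_0$ and right face $x=x_1$ as Temperley-Lieb diagrams on five strands, numbered by increasing $\theta$, with the usual cup-cap generators $e_1,\dots,e_4$. Fix the direction along the $y$-axis in which all words and diagrams are read, so that a move from the side of smaller $x$ along a lane of level $i$ inserts $\pp=e_1e_2$. At level $i+1$ it then inserts $\qq=e_3e_4$. Moves from the other side insert $\pb=e_2e_1$ and $\qb=e_4e_3$.

If the left and right faces carry diagrams $f$ and $g$, let $\langle f,g\rangle\in\mathbb F_2$ be $1$ exactly when the dividing set of the box is connected. By (B2), we may expand bilinearly using $\pb=1+\pp$ and $\qb=1+\qq$. As diagrams, $\qq^2=\qq$ and $\qq\pp\qq=\qq\pp$. So we need only five diagrams. Number the endpoints cyclically, with $1,\dots,5$ on the side that is read first. Then
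$$\begin{array}{rl}
1:&(1,10)(2,9)(3,8)(4,7)(5,6),\\
\pp:&(1,2)(3,10)(4,7)(5,6)(8,9),\\
\qq:&(1,10)(2,9)(3,4)(5,8)(6,7),\\
\pp\qq:&(1,2)(3,10)(4,9)(5,8)(6,7),\\
\qq\pp:&(1,2)(3,4)(5,10)(6,7)(8,9).
\end{array}$$
Edge rounding joins endpoint $k$ of $f$ to endpoint $k+1$ of $g$, modulo $10$. To confirm the sign, note that the opposite shift gives $\langle\pb,1\rangle=\langle1,\pp\rangle=1$. By (B3), a lane in $\R^3$ would then have bypasses on both sides, forming an overtwisted disk. Tracing the curves, we find for these five diagrams that
\begin{equation}\label{eq:order}
\langle f,g\rangle=1\iff f\succeq g,\qquad\text{where }1\prec\pp,\qq\prec\pp\qq\prec\qq\pp
\end{equation}
and $\pp$, $\qq$ are incomparable.

\begin{lemma}\label{lem:exchange}
Let $n\geq0$. Take as ports lanes spelling $(i+1)\,i\,(i+1)^n$ on the left face and $(i+1)^n\,i\,(i+1)$ on the right face. Then the box is a gate of weight $0$.
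\end{lemma}

We call it an \emph{exchange gate}.

\begin{proof}
Name the left ports, in order, $h,b,T$, and the right ports $T',b',h'$. Here $T$ and $T'$ are sets of $n$ lanes. A half turn about the $\theta$-direction is a contact symmetry exchanging primed and unprimed ports. Every definition below includes its image under this symmetry.

A pair $(A,D)$ is allowed if the following hold.
\begin{itemize}
\item If $b'\in D$, then $b\in A$.
\item If $h'\in D$, then $h\in A$, or $A$ meets $T$, or $A$ meets $T'$ and contains $b,b'$.
\item If $D$ meets $T'$, then $h\in A$, or $A$ meets $T$ and $b,b'\notin D$.
\end{itemize}
These conditions are upward closed. An allowed pair is good if it has one of the following types.
\begin{itemize}
\item[(a)] $A$ misses $T'\cup\{h'\}$ and does not contain both $b$ and $b'$.
\item[(b)] $\{b,b'\}\subset A\subset T\cup\{b,b'\}$, and $D$ meets $T'$.
\item[(c)] $b\in A\subset T\cup T'\cup\{b\}$, and $b'\in D$.
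\end{itemize}
An allowed pair below one of these has the same type or type (a).

\emph{Connectivity.} Let $(A,D)$ be allowed, with $A\cap D=\emptyset$, and let $f,g$ be its diagrams. On the left face, ports in $A$ insert unbarred letters and ports in $D$ insert barred ones. On the right face it is the reverse. The letters $(\beta,\beta')$ at $b,b'$ are one of
$$(1,1),\quad(\pp,1),\quad(\pp,\pp),\quad(1,\pb),\quad(\pb,\pb),\quad(\pp,\pb).$$
By (\ref{eq:order}), $\langle\beta,\beta'\rangle=1$ except in the last case, where $b,b'\in A$. We have $\qq\qb=\qb\qq=\qq\beta\qb=0$. Put $\zz=\qb\pp\qq=\pp\qq+\qq\pp$. Then (\ref{eq:order}) gives the following values of $\langle f,g\rangle$.
$$\begin{array}{c|ccccccc|ccc}
f\backslash g&1&\qq&\pp&\pp\qq&\pb&\pb\qq&\qq\pb&\qb&\qb\pp&\zz\\ \hline
\qq&1&1&0&0&1&1&1&0&0&0\\
\pp\qq&1&1&1&1&0&0&1&0&1&1\\
\pb\qq&0&0&1&1&1&1&0&0&1&1\\
\zz&0&0&0&0&0&0&1&0&1&1
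\end{array}$$
Up to symmetry there are four cases.

\emph{Case 1: $h\in A$.} If $D$ meets $T$, then $f=0$ and the pair is not good. Otherwise $f=\qq\beta$, and (\ref{eq:order}) gives $\langle\qq\beta,g\rangle=\langle\beta,g|_{\qq=1}\rangle$. This is $0$ if $A$ meets $T'\cup\{h'\}$, and is $\langle\beta,\beta'\rangle$ otherwise. So the pair is connected exactly when it is good.

\emph{Case 2: $A\subset\{b,b'\}$.} Then $(f,g)=(\beta,\beta')$, and the same conclusion holds.

\emph{Case 3: $h,h'\notin A$, and $A$ meets $T$ but not $T'$.} Suppose first that $\{b,b'\}\not\subset A$, so that the pair is good. Then $f=\beta\qq$, and $g$ is $\beta'$, $\beta'\qq$ or $\qq\beta'$. The last occurs only if $b,b'\notin D$. All the corresponding entries are $1$. If $b,b'\in A$, then $f$ is $\pp\qq$ or $\zz$. We have $g=\qq\pb$ if $D$ meets $T'$, and $g\in\{\pb,\pb\qq\}$ if not. Again the pair is connected exactly when it is good.

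\emph{Case 4: $h,h'\notin A$, and $A$ meets both $T$ and $T'$.} If $D$ meets $T\cup T'$, then $f$ or $g$ is $0$ and the pair is not good. Otherwise
$$f\in\{\beta\qq,\qb\beta\qq\},\qquad g\in\{\qb\beta',\qb\beta'\qq\}.$$
If $\beta'=1$, the value is $0$ and the pair is not good. If $\beta=\beta'=\pp$, the value is $1$ and the pair has type (c). Up to symmetry, only the case $b,b'\in A$ remains. No good pair has this set $A$. Removing one port from $A$ does not give a good pair either, since $D$ misses $T\cup T'\cup\{b,b'\}$. So this pair is neither good nor immediately above a good pair.

This proves (G1) and (G2).

\emph{The map $\phi$.} Let $\mu$ and $\mu'$ be the maxima of $s$ on $T$ and $T'$, or $0$ if $n=0$. Put
$$\gamma=\max\big\{\min\{\sigma(\mu),1-\sigma(s_h)\},\ \min\{\sigma(\mu'),1-\sigma(s_{h'})\}\big\},$$
and define
\begin{align*}
\phi_{b'}&=\min\{\rho(s_b),(1-2\gamma)_+\},\\
\phi_{h'}&=\max\{\rho(s_h),\ \rho(\mu),\ \rho(\min\{\mu',s_b,s_{b'}\})\},\\
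\phi_{t'}&=\max\{\rho(s_h),\ \min\{\rho(\mu),(2\gamma-1)_+\}\}\qquad(t'\in T').
\end{align*}
The pair $(A,D)$ of (G3) is allowed, since $(1-2\gamma)_+$ and $(2\gamma-1)_+$ are never both positive. Assume that it is good. Put $\mathcal I=\{a:s_a=1\}$ and $\mathcal O=\{a:\phi_a=1\}$. We must show $|\mathcal O|\geq|\mathcal I|$.

Suppose $\gamma=0$. If $b\in\mathcal I$, then $b'\in\mathcal O$. If $\mathcal I$ meets $T\cup\{h\}$, then $s_h=1$, so $T'\cup\{h'\}\subset\mathcal O$. These statements and their symmetric versions give the inequality.

Suppose $\gamma>0$. By symmetry, assume $\mu>\frac34$ and $s_h<1$. Then $A$ meets $T$, so goodness gives $h'\notin A$. If $\mathcal I$ met $T'$, we would have $\gamma=1$ and so $b,b'\notin D$. This is impossible for a good pair with $A$ meeting both $T$ and $T'$. Hence $\mathcal I\subset T\cup\{b,b'\}$. Now $h'\in\mathcal O$, and $h\in\mathcal O$ as well if $b,b'\in\mathcal I$. Finally, if $\mathcal I$ meets $T$, then $s_h\geq\frac34$ or $\gamma=1$, and in both cases $T'\subset\mathcal O$. This proves (G3).
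\end{proof}

\section{Ribbon surfaces with Legendrian boundary}

A \emph{ribbon surface} is an immersion $\Sigma\to Y$ whose only singularities are disjoint arcs of transverse double points. Each must have as preimage one properly embedded arc and one interior arc, called a \emph{slit}. A ribbon surface pushes into $Y\times[0,1]$ as an embedded surface. Conversely, a surface in $Y\times[0,1]$ whose height function is Morse with no interior maximum is isotopic to such a push-in, by the usual decomposition into disks and bands.

For any surface in $Y\times[0,1]$ with Legendrian boundary $L$, the number $tb(L)$ is the Euler number of the normal bundle relative to the contact framing. For a ribbon surface it is therefore the twisting of $\xi$ along $L$ relative to $\Sigma$.

Given a function $g(x)$ and an interval of integers $J=[j_0,j_1]$, define a \emph{sheet} in the model of Section 3 by
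$$W(g,J)=\{(x,g(x),\theta):(2j_0-1)\pi\leq\theta-\arctan g'(x)\leq(2j_1+1)\pi\}.$$
We coorient it by $\partial_y$. It is convex, with dividing set $\{\cos\theta=0\}$ and one positive strip for each $i\in J$. Its two edges are Legendrian, and $\xi$ is negatively tangent to it along them. If $g'=0$ at both ends, then $W(g,\{i\})$ has the form of a wire between two lanes of level $i$. Two such sheets are disjoint if their graphs are disjoint or their levels differ by at least $2$.

Fix an odd monotone function $g_0$ with $g_0'(0)\neq0$ and $|g_0(x)|=1$ for $|x|\geq\frac12$. Choose its sign so that, for $x<0$, its graph is read before that of $-g_0$. A \emph{junction} is a ball in $Y$ with model coordinates
$$|x|\leq2,\qquad|y|\leq2,\qquad0\leq\theta\leq(2m+2)\pi,$$
which $\Sigma$ meets in the cooriented sheets $W(g_0,[1,m])$ and $W(-g_0,J)$. Here $J\subset[1,m]$, and $J$ may be empty. The parts of these sheets with $|x|<1$ are called \emph{bands}.

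\begin{lemma}\label{lem:position}
Let $\Sigma$ be a ribbon surface with Legendrian boundary $L$. After an ambient isotopy keeping $L$ Legendrian, there are disjoint junctions such that removing the bands from $\Sigma$ leaves disjoint embedded disks.
\end{lemma}

\begin{proof}
Extend the slits, one at a time, to disjoint properly embedded arcs which miss the other preimages of double arcs. This is possible because every piece of a surface cut along properly embedded arcs still meets its boundary. Add further arcs so that, with these preimages, they cut $\Sigma$ into disks. We build a junction around each extended slit $\lambda$. The added arcs are treated in the same way, with one sheet.

Near $\lambda$, a narrow strip of $\Sigma$ passes through a wide one. For one of the two directions of $\lambda$, there is an orientation-preserving diffeomorphism from this cooriented configuration to
$$W(\pm x,[1,m])\cup W(\mp x,J),\qquad J\subset[2,m-1],$$
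where $\pm$ is the sign of $g_0'(0)$. We arrange that it is a contact identification.

The arc $\lambda$ meets $L$ in four points. Near each, choose a Darboux chart taking the oriented link $L$ to the corresponding edge of the model. Isotope $\Sigma$, fixing $L$, to agree with the model there. Next make the three remaining subarcs of $\lambda$ Legendrian, by an ambient isotopy away from $L$. Stabilize them until $\xi$ twists sufficiently negatively along each, relative to the sheets.

The model is the 1-jet space of its $\theta$-axis. By the Legendrian neighborhood theorem, the four charts extend along $\lambda$ after we add multiples of $2\pi$ to their $\theta$-coordinates. Choose these multiples so that the framing $\partial_y$ agrees with that of the sheets. This determines $m$ and $J$. An isotopy fixed near $L$ now makes the sheets agree with the model near all of $\lambda$. Prolong $\lambda$ slightly, parametrizing the new pieces so that $\theta$ covers $[0,(2m+2)\pi]$.

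Finally, for small $\epsilon$, deform the function $\pm x$ inside $|x|\leq3\epsilon$ until it equals $\epsilon g_0(x/\epsilon)$ on $|x|\leq2\epsilon$. Do so through functions whose only zero is a simple zero at $0$. The two sheets follow, with Legendrian edges. Rescaling $x$ and $y$ gives a junction.
\end{proof}

Let $\Delta$ be one of the disks. Its boundary consists of arcs of $L$ and of \emph{sides}, which are segments in the planes $x=\pm1$. We round its corners outward. Near a corner, Legendrian curves are lifts of curves in the $(x,\theta)$-plane by $dy=\tan\theta\,dx$. Prolong the side slightly, and return to $L$ within $|x|\geq1$ along a small embedded curve with $\int\tan\theta\,dx=0$. The disk follows as a graph, flat near the prolonged side.

Now stabilize the arcs of $L$ in $\partial\Delta$ positively, until $\xi$ makes several negative turns relative to $\Delta$ along each of them. This does not change $tb(L)+rot(L;\Sigma)$. As in \cite[Proposition 3.1]{ho1}, perturb $\Delta$ to a convex disk, fixing its boundary and a neighborhood of its sides, with a transverse contact vector field equal to $\partial_y$ near the sides.

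For a component $R$ of the positive region of one of the disks, let $l_R$ be the number of arcs of $R\cap\partial\Delta$ which lie on sides. Let $k_R$ be the number of its other boundary arcs on $\partial\Delta$.

\begin{lemma}\label{lem:count}
$\displaystyle tb(L)+rot(L;\Sigma)+\chi(\Sigma)=\sum_R(2-l_R-2k_R).$
\end{lemma}

\begin{proof}
On a band with $j$ positive strips, $\xi$ twists $-j$ times along each side and does not twist along the edges. Hence
$$tb(L)=\sum_\Delta tb(\partial\Delta)+\sum_Rl_R.$$
Trivialize $\xi$ over $\Sigma$ by a section equal to $\partial_\theta$ on the bands. Sides and edges contribute no rotation. Each band creates four corners of the disks. These are negative tangencies, so each contributes $-\frac14$. Hence
$$rot(L;\Sigma)=\sum_\Delta rot(\partial\Delta)+\#\{\text{bands}\}.$$
Also $\chi(\Sigma)=\#\{\text{disks}\}-\#\{\text{bands}\}$.

For a convex disk, $tb=-\frac12\#(\Gamma_\Delta\cap\partial\Delta)$ and $rot=\chi(R_+)-\chi(R_-)$ \cite{k}. In a tight manifold all components of $R_\pm$ are disks, so
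$$tb(\partial\Delta)+rot(\partial\Delta)+1=2\chi(R_+)+2tb(\partial\Delta)=2\sum_{R\subset\Delta}(1-l_R-k_R).$$
Adding these formulas proves the lemma for tight $\xi$, the only case in which it is used.
\end{proof}

\section{A slice genus bound for Thurston-Bennequin invariants}

We will fill each junction with exchange gates. The pattern is described by three moves on consecutive letters of a word in $\{1,\dots,m\}$.
\begin{itemize}
\item[(M1)] Replace $ij$ by $ji$, where $|i-j|\geq2$.
\item[(M2)] Replace $(i+1)\,i\,(i+1)^n$ by $(i+1)^n\,i\,(i+1)$, where $n\geq0$.
\item[(M3)] Insert or delete a letter.
\end{itemize}
The \emph{cost} of a sequence of moves is the number of moves (M3) in it. Note that (M2) may be used in one direction only. For $n=0$ it replaces $(i+1)\,i$ by $i\,(i+1)$.

\begin{lemma}\label{lem:shift}
If $u'$ is a rearrangement of a word $u$, then for every $r$ we can transform $u^r$ into $(u')^r$ at cost at most $2m|u|$.
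\end{lemma}

\begin{proof}
Let $w$ be the subword of $(u')^{r+m}$ which keeps each letter $i$ only in the factors numbered $i+1,\dots,i+r$. Match the occurrences of each letter in $u^r$ and in $w$, in order. If an occurrence of $i$ precedes an occurrence of $i+1$ in $u^r$, it also does so in $w$. So a shortest sequence of adjacent transpositions from $u^r$ to $w$ uses only (M1), and (M2) with $n=0$. Now fill in the first $m$ factors of $w$ and delete the last $m$.
\end{proof}

\begin{lemma}\label{lem:words}
Let $u,u'$ be orderings of $\{1,\dots,m\}$, and let $v,v'$ be orderings of a subset $J$. If $M=N^2$, then $u^Mv^M$ can be transformed into $(v')^M(u')^M$ at cost $O(N)$, with a constant depending only on $m$.
\end{lemma}

\begin{proof}
Put $c=m\,(m-1)\cdots1$ and $d=\prod_{j\in J}j^N$. Since $d$ is a rearrangement of $v^N$, Lemma \ref{lem:shift} transforms $u^Mv^M$ into $c^Md^N$ at cost $O(N)$.

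For $j\geq2$, let $c_j$ be $c$ with $j$ and $j-1$ transposed, and let $c_1=c$. We can transform $c\,j^N$ into $j^Nc_j$ at no cost. Indeed, the block $j^N$ passes the letters below $j-1$ by (M1). It passes the pair $j\,(j-1)$ by (M2) with $n=N$, a step which is not needed if $j=1$. It passes $j+1$ by (M2) with $n=0$, and the remaining letters by (M1).

Thus $c^Mj^N$ becomes $j^Nc_j^M$ at no cost, and then $j^Nc^M$ at cost at most $2m^2$. There are at most $mN$ blocks in $d^N$, so we reach $d^Nc^M$ at cost $O(N)$. Lemma \ref{lem:shift} finishes the transformation.
\end{proof}

\begin{proposition}\label{prop:ribbon}
A ribbon surface $\Sigma$ with Legendrian boundary $L$ in a tight contact manifold satisfies $tb(L)+rot(L;\Sigma)\leq-\chi(\Sigma)$.
\end{proposition}

\begin{proof}
Put $\Sigma$ in the position of Section 4, and choose thin disjoint invariant neighborhoods $\Delta\times[-\epsilon,\epsilon]$ of the disks. For each $M=N^2$ we construct a network.

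Divide $[-\epsilon,\epsilon]$ into $M$ equal periods. In each period choose disjoint closed intervals $I_R$, one for each positive component $R$ of $\Delta$. If $k_R=0$, make $\Delta\times I_R$ the polygon gate of $R$. Lemma \ref{lem:polygon} applies because $\partial\Delta$ has positive arcs outside its sides. The ports are lanes in the planes $x=\pm1$ of the junctions. If $k_R>0$, use no gate, but mark a lane over each of the $l_R$ arcs on the sides, at distinct heights in $I_R$. Make the same choices in every period.

In a junction, the ports and marked lanes now spell $u^Mv^M$ on $x=-1$ and $(v')^M(u')^M$ on $x=1$, as in Lemma \ref{lem:words}. Take the sequence of moves given by that lemma, and divide the region $|x|\leq1$ into slabs, one for each move. For a move (M2), put an exchange gate across the slab, over a $y$-interval containing only the letters involved. Continue every other surviving letter $i$ across its slab by a sheet $W(g,\{i\})$, with $g$ constant near the ends. The graphs can be chosen to miss the gates and each other, except for the two that cross in a move (M1). So all the sheets in a slab are disjoint.

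Join consecutive sheets. Those which run from a port to a port are the wires of our network, and we discard the others. Each free port is thereby matched with its own marked lane or its own move (M3). Proposition \ref{prop:network} gives
$$M\sum_{k_R=0}(2-l_R)\leq M\sum_{k_R>0}l_R+O(N).$$
Divide by $M$ and let $N\to\infty$. By Lemma \ref{lem:count},
$$tb(L)+rot(L;\Sigma)+\chi(\Sigma)\leq\sum_{k_R=0}(2-l_R)-\sum_{k_R>0}l_R\leq0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An overtwisted disk violates (\ref{eq:main}), so assume that $\xi$ is tight.

We pass to transverse links. If $\partial\Sigma$ is positively transverse, a nowhere zero section of $\xi$ over $\Sigma$ frames $\partial\Sigma$. The self-linking number $sl(\Sigma)$ is the Euler number of the normal bundle of $\Sigma$ relative to this framing. The transverse push-off of a Legendrian link has $sl=tb-rot$, and every transverse link is such a push-off. Reversing the coorientation of $\xi$ changes the sign of $rot$. So it suffices to prove
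\begin{equation}\label{eq:sl}
sl(\Sigma)\leq-\chi(\Sigma),
\end{equation}
and Proposition \ref{prop:ribbon} proves this when the height function has no interior maximum.

Suppose the height function is Morse with $k$ interior maxima. Drag them to $Y\times\{1\}$ along generic ascending arcs, and remove small disks around them. We obtain a surface $\Sigma^\circ$ with no interior maximum. Its new boundary components $U_1,\dots,U_k$ can be taken to be transverse unknots with $sl=-1$, in disjoint Darboux balls missing $\partial\Sigma$. Then
$$\chi(\Sigma^\circ)=\chi(\Sigma)-k,\qquad sl(\Sigma^\circ)=sl(\Sigma)-k.$$

Regard the normal bundle $\nu$ of $\Sigma^\circ$ as a complex line bundle. For a small nowhere zero section $f$ of $\nu^{\otimes n}$, the set $\Sigma_n=\{z\in\nu:z^n=f\}$ is an embedded $n$-fold cover of $\Sigma^\circ$. Choose $f$ over each $U_i$ so that the cover is the $(n,-1)$-cable of $U_i$. This choice extends over $\Sigma^\circ$, because every component of $\Sigma^\circ$ has a boundary component in $\partial\Sigma$.

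After scaling $f$ down, $\Sigma_n$ is $C^2$-close to the covering map. So it has transverse boundary and no interior maximum. Its normal bundle and boundary framing are pulled back from $\Sigma^\circ$, so $sl(\Sigma_n)=n\,sl(\Sigma^\circ)$.

The cable of $U_i$ is the closure of an $n$-braid with $n-1$ negative crossings. It is an unknot with $sl=1-2n$. A smooth isotopy in its Darboux ball, extended to preserve the height function, takes it to a transverse unknot with $sl=-1$. We do this for every $i$ and apply the ribbon case of (\ref{eq:sl}). This gives
$$n(sl(\Sigma)-k)+k(2n-2)\leq-n(\chi(\Sigma)-k),$$
that is, $sl(\Sigma)+\chi(\Sigma)\leq2k/n$. Letting $n\to\infty$ proves (\ref{eq:sl}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:milnor}]
The binding is transverse, and its self-linking number with respect to a page $F$ is $-\chi(F)$. This number depends only on the relative homology class of the spanning surface. So (\ref{eq:sl}) gives $\chi(\Sigma)\leq\chi(F)$ for every $\Sigma$ in that class.
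\end{proof}

\section{Rational $\tau$ invariants of tight contact structures}

Let $K$ have order $q$ in the connected manifold $Y$, and let $F$ be a rational Seifert surface, so that $\partial F$ covers $K$ with degree $q$. For a Legendrian representative $L$, the number $q\cdot tb_\Q(L)$ is the intersection number of $F$ with the contact push-off of $L$. The number $q\cdot rot_\Q(L;F)$ is the winding number of $TL$ along $\partial F$ in a trivialization of $\xi$ over $F$ \cite{be}.

\begin{lemma}\label{lem:rational}
If $\xi$ is tight and $\Sigma$ is a Seifert framed slice surface for $(K,F)$, then
$$tb_\Q(L)+|rot_\Q(L;F)|\leq-\frac1q\chi(\Sigma).$$
\end{lemma}

\begin{proof}
Place the cable $\partial\tilde F$ in a thin neighborhood of the transverse push-off of $L$. It is then transverse, and its normal bundle is pulled back from that of $K$. The pulled back contact framing of $L$ differs from the framing of $\tilde F$ by $q\cdot tb_\Q(L)$. As for an ordinary push-off, the framing given by a section of $\xi$ over $F$ differs from the contact framing by $-q\cdot rot_\Q(L;F)$. Hence
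$$sl(\Sigma)=sl(\tilde F)=q\,(tb_\Q(L)-rot_\Q(L;F)).$$
Now apply (\ref{eq:sl}) for both coorientations of $\xi$.
\end{proof}

A \emph{cobordism} from $(K,F)$ to $(K',F')$ is a connected oriented surface $C\subset Y\times[0,1]$ from $K\times\{0\}$ to $K'\times\{1\}$ such that the cycle $F+qC-F'$ is null-homologous.

\begin{definition}
We set
$$\tf(Y,K,F)=\sup\Big\{\tfrac12\big(tb_\Q(L')+rot_\Q(L';F')+1\big)-g(C)\Big\},$$
where $L'$ is a Legendrian knot and $C$ is a cobordism from $(K,F)$ to $(L',F')$.
\end{definition}

Consider the following two properties of a function $t(K,F)$.
\begin{itemize}
\item[(T1)] $tb_\Q(L)+rot_\Q(L;F)\leq2t(K,F)-1$ for every Legendrian representative $L$.
\item[(T2)] $t(K',F')\leq t(K,F)+g(C)$ for every cobordism $C$ from $(K,F)$ to $(K',F')$.
\end{itemize}
The function $\tf$ has both, since cobordisms can be reversed and composed. By its definition, $\tf\leq t$ for every $t$ which has both.

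\begin{proof}[Proof of Theorem \ref{thm:tau}]
Suppose $\xi$ is tight. The first inequality is (T1). For the second, let $C$ be a cobordism from $(K,F)$ to $(L',F')$, with normal bundle $\nu$. The cable $\partial\tilde F$ has the form $\{z^q=f\}$ for a nowhere zero section $f$ of $\nu^{\otimes q}$ over $K$. Extending $f$ over $C$ gives a $q$-fold cover $C_q$ of $C$ which is disjoint from $C$.

Disjoint cobordisms preserve rational linking numbers. So the upper boundary of $C_q$ is the $q$-strand cable of $L'$ having linking number zero with $L'$, which is $\partial\tilde F'$. Stacking $C_q$ on $\Sigma$ gives a Seifert framed slice surface for $(L',F')$ with Euler characteristic $\chi(\Sigma)-2q\,g(C)$. By Lemma \ref{lem:rational},
$$tb_\Q(L')+rot_\Q(L';F')-2g(C)\leq-\frac1q\chi(\Sigma).$$
This is the second inequality. Taking $\Sigma$ to be a push-in of $\tilde F$ shows that $\tf$ is finite.

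If $\xi$ is overtwisted, choose $L$ to miss an overtwisted disk. Sum it with the boundaries of parallel copies of that disk, oriented so that $rot\geq0$. Each sum preserves the knot type and raises $tb_\Q+rot_\Q$ by at least $1$. So $\tf=\infty$.

Finally, suppose $Y$ is closed and $c(\xi)\neq0$. Then $\tau^\ast_{c(\xi)}$ satisfies (T1) by (\ref{eq:lw}). Applied to a product, the relative adjunction inequality \cite[Theorem 1]{hr1} says that $\tau_\alpha$ changes by at most $g(C)$ under a cobordism, for each nonzero Floer class $\alpha$. Since $\tau^\ast_{c(\xi)}(Y,K,F)=-\tau_{c(\xi)}(-Y,K,F)$ \cite{h} \cite{lw}, it satisfies (T2) as well. Hence $\tf\leq\tau^\ast_{c(\xi)}$. An example of strict inequality is given below.
\end{proof}

\section{Examples - Giroux torsion and the 3-sphere}

Let $Y$ be a closed irreducible 3-manifold containing an incompressible torus. It carries tight contact structures $\xi$ with positive Giroux torsion \cite{hkm1}, and these have $c(\xi)=0$ \cite{ghv}. So neither (\ref{eq:lw}) nor the results of \cite{hr2} apply to them. Let $K$ be the connected binding of an open book supporting such a $\xi$, with page $F$. A Legendrian approximation of $K$, for the appropriate coorientation, has $tb+rot=2g(F)-1$. Theorem \ref{thm:tau} then gives
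$$\tf(Y,K,F)=g(F),$$
and $K$ bounds no surface of smaller genus in $Y\times[0,1]$ in the class of $F$.

Now consider $(S^3,\xi_{std})$, which is tight by Bennequin's theorem. Corollary \ref{cor:milnor} shows that the positive torus knot $T_{a,b}$ has slice genus $(a-1)(b-1)/2$. This is the Milnor conjecture, first proved in \cite{km}, and proved combinatorially in \cite{ra}.

On $S^3$, the right side of (\ref{eq:lw}) is $2\tau(K)-1$. Half of Rasmussen's invariant $s$ also satisfies (T1) \cite{p2} \cite{sh} and (T2) \cite{ra}. Hedden and Ording \cite{hor} showed that the 2-twisted positive Whitehead double of the right-handed trefoil has $\tau=0$ and $s=2$. Its mirror image $K$ therefore satisfies
$$\tau^\flat_{\xi_{std}}(S^3,K)\leq\tfrac12s(K)=-1<0=\tau^\ast_{c(\xi_{std})}(S^3,K).$$

\end{document}
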